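\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,enumerate,hyperref}
\usepackage[T1]{fontenc}
\usepackage[a4paper, vmargin={2cm,3cm}, includehead]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CP}{\mathcal P}
\newcommand{\CU}{\mathcal U}
\newcommand{\Krat}{\CK_{\mathrm{rat}}}
\newcommand{\hh}{\mathfrak h}
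\newcommand{\ve}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Norm}[1]{\Bigl\lVert #1\Bigr\rVert}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Pointwise convergence without commutativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frantzikinakis and Host proved that the averages of $f(T^nx)\,g(S^{p(n)}x)$ converge in the mean when $T$ has zero entropy, $S$ is arbitrary, and $\deg p\geq 2$. They conjectured that convergence also holds almost everywhere. We prove the conjecture, for all $S$ and $p$, when $T$ has singular spectrum and when $T$ is two-step distal. No weaker assumption on the spectral measure of $f$ alone suffices. The main ingredient is a pointwise ergodic theorem for bilinear averages along two distinct nonlinear polynomials with the same leading term. The conjecture remains open for general $T$ of zero entropy.
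\end{abstract}

\maketitle

\section{Introduction and main results}

Let $T,S$ be invertible measure preserving transformations of a Lebesgue probability space $(X,\mu)$, and let $p$ be an integer polynomial with $\deg p\geq2$. This article is about the almost everywhere behavior of the averages
\begin{equation}\label{E:main}
\frac1N\sum_{n=1}^N f(T^nx)\cdot g(S^{p(n)}x).
\end{equation}
For bounded $f,g$, almost everywhere convergence was proved by Krause, Mirek, and Tao~\cite{KMT} when $T=S$, and by Kosz, Mirek, Peluse, Wan, and Wright~\cite{KMPWW} when $T$ and $S$ commute.

For unrelated $T$ and $S$ even mean convergence can fail~\cite[Lemma~4.1]{FLW}. Frantzikinakis and Host~\cite[Theorem~1.1]{FH} discovered that it does hold as soon as $T$ has zero entropy, and Xiao~\cite{X} extended their theorem to averages with more terms. The form of the iterates matters. Convergence can fail for two zero entropy transformations if both iterates are linear~\cite{A,HSY2}, or if both are nonlinear~\cite{HSY1,KS}.

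Frantzikinakis and Host conjectured that, under the hypotheses of their theorem, the averages~\eqref{E:main} converge almost everywhere. In~\cite[Proposition~1.5]{FH} they derived this from the unproved assumption that, for every $k$, the averages
\begin{equation}\label{E:corr}
\frac1N\sum_{n=1}^N g_1(S^{p(n+1)}x)\cdots g_k(S^{p(n+k)}x)
\end{equation}
converge almost everywhere, and they noted that this assumption was regarded as very hard already for $k=2$ and $p(n)=n^2$. As far as we know, for arbitrary $S$ the conjecture has been available only when $T$ has discrete spectrum, where it reduces to Bourgain's polynomial ergodic theorem~\cite{B89}.

\subsection{Results}
We call $T$ \emph{two-step distal} if it is isomorphic to a skew product $(z,y)\mapsto(z+\alpha,\phi(z)y)$ on $Z\times G/G'$ with Haar measure. Here $Z$ is a compact abelian group, $G'$ is a closed subgroup of a compact group $G$, and $\phi\colon Z\to G$ is measurable. We write $\CK(T)$ and $\Krat(T)$ for the Kronecker factor and the rational Kronecker factor.

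\begin{theorem}\label{T:main}
Let $T,S$ be measure preserving transformations of $(X,\mu)$, let $p\in\Z[n]$ have degree at least $2$, and let $f\in L^2(\mu)$ and $g\in L^\infty(\mu)$. Suppose that one of the following holds.
\begin{enumerate}[\upshape(i)]
\item The spectral measure of $f$ for $T$ is singular. More generally, it suffices that this holds in almost every ergodic component of $T$.
\item $T$ is two-step distal.
\end{enumerate}
Then the averages~\eqref{E:main} converge almost everywhere. The limit is $0$ if $\E(f|\Krat(T))=0$ or $\E(g|\Krat(S))=0$.
\end{theorem}

Nothing is assumed about $S$. Case~(i) covers every $f$ when $T$ is rigid, and so it covers a generic transformation. Case~(ii) covers the skew products $(z,y)\mapsto(z+\alpha,y+\phi(z))$ on $\T^2$ and all ergodic two-step nilsystems, which may have a Lebesgue component in their spectrum.

Both cases come from one statement. Zero entropy says, roughly, that most orbit segments of length $H$ lie close to a set of $\exp(o(H))$ points. We ask instead that they lie close to a subspace of dimension $o(H)$, which may depend on the Kronecker coordinate. Put
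$$
W_Hf(x):=(f(Tx),\dots,f(T^Hx))\in\C^H .
$$

\begin{definition}
A function $f\in L^2(\mu)$ is \emph{thin} for $T$ if, for every $\ve>0$ and all large $H$, there is a $\CK(T)$-measurable family of subspaces $V(x)\subset\C^H$ such that
\begin{equation}\label{E:thin}
\int\bigl(\dim V(x)+\dist(W_Hf(x),V(x))^2\bigr)\,d\mu(x)\leq\ve H.
\end{equation}
\end{definition}

\begin{theorem}\label{T:thin}
The conclusions of Theorem~\ref{T:main} hold whenever $f$ is thin for $T$.
\end{theorem}

The main work lies in the next result, which contains the case $k=2$ of~\eqref{E:corr} for every $p$.

\begin{theorem}\label{T:bilinear}
Let $(X,\mu,S)$ be a system, let $u,v\in L^\infty(\mu)$, and let $P,Q\in\Z[n]$ satisfy $1\leq\deg(Q-P)<\deg P$. For $\beta\in\T$ consider the averages
\begin{equation}\label{E:bilinear}
\frac1N\sum_{n=1}^N\e(n\beta)\,v(S^{P(n)}x)\,u(S^{Q(n)}x).
\end{equation}
\begin{enumerate}[\upshape(i)]
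\item If $\beta=0$, they converge almost everywhere, and the limit is $0$ if $\E(u|\Krat(S))=0$.
\item If $\E(u|\CK(S))=0$, then for each $\beta$ they converge to $0$ almost everywhere.
\end{enumerate}
\end{theorem}

Part~(i) is a case of the Furstenberg--Bergelson--Leibman conjecture. For general systems, the earlier multilinear cases concern two linear iterates~\cite{B90} or polynomials of distinct degrees~\cite{KMT,KMPWW}; the recent preprint~\cite{O} treats linear iterates of a mixing transformation. Pairs such as $n^2,\,n^2+n$ appear to be new.

We record two consequences. The first is a uniform Wiener--Wintner theorem along polynomials; see~\cite{FFKLMS} for a Wiener--Wintner theorem along the primes. The second is a pointwise counterpart of the recurrence theorem~\cite[Theorem~1.3]{FH}.

\begin{corollary}\label{C:WW}
Let $\deg p\geq2$ and let $g\in L^\infty(\mu)$ satisfy $\E(g|\Krat(S))=0$. Then for almost every $x$,
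$$
\lim_{N\to\infty}\ \sup_{\theta\in\T}\Bigl|\frac1N\sum_{n=1}^N\e(n\theta)\,g(S^{p(n)}x)\Bigr|=0.
$$
\end{corollary}

\begin{corollary}\label{C:rec}
Let $\deg p\geq2$ and $p(0)=0$, and let $A$ be a set such that $\one_A$ is thin for $T$. Then for every $S$ and almost every $x\in A$, the density of the set
$\{n\in\N\colon T^nx\in A,\ S^{p(n)}x\in A\}$
exists and is positive.
\end{corollary}

\subsection{Methods}
As in~\cite{FH}, we show that the sequence $(g(S^{p(n)}x))$ is too irregular to correlate with the sequence $(f(T^nx))$. The argument of~\cite{FH} uses correlations of all orders. Ours uses only pair correlations, twisted by the eigenvalues of $T$. When these vanish, the segments of $(g(S^{p(n)}x))$ are spread over all directions of $\C^H$, and so they are nearly orthogonal to $V$. Without the twist this is the classical principle that sequences with mutually singular spectral measures do not correlate~\cite{CKM}.

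For Theorem~\ref{T:bilinear}, note that the configuration $x,\ x+P(n),\ x+Q(n)$ has the form $y-P(n),\ y,\ y+(Q-P)(n)$, in which the degrees are distinct. At a single scale we can therefore use the multilinear Weyl inequality of~\cite{KMPWW}, which builds on work of Peluse~\cite{P}. This change of variables does not help with the supremum over $N$, since that supremum is taken at the point $x$.

To control the supremum we fix $v$ and regard~\eqref{E:bilinear} as a linear operator on $L^2(\mu)$. On the major arcs it is approximated by a fixed operator of small norm placed between two families of spectral multipliers. We treat small scales by the Rademacher--Menshov argument and large scales by chaining. This division of the scales, and both tools, go back to Bourgain~\cite{B89} and were developed for bilinear averages in~\cite{KMT}. The linear point of view lets us carry out this part entirely in $L^2$.

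\subsection{Is the spectral assumption necessary?}
Among conditions on the spectral measure of $f$ alone, singularity is the exact criterion for convergence.

\begin{proposition}\label{P:sharp}
Let $\deg p\geq2$ and let $\sigma$ be a finite positive measure on $\T$ that is not singular. Then there are $T,S$, a function $f\in L^2(\mu)$ whose spectral measure for $T$ is $\sigma$, and $g\in L^\infty(\mu)$, such that the averages~\eqref{E:main} do not converge almost everywhere.
\end{proposition}

The transformation $T$ in this example has positive entropy, so it does not contradict the conjecture.

\subsection{Further directions}
Our results fall short of the full conjecture of~\cite{FH}.

\begin{problem*}
Do the averages~\eqref{E:main} converge almost everywhere for every $T$ of zero entropy? Do they when $T$ is a horocycle map or a nilsystem of step at least three?
\end{problem*}

Pair correlations cannot settle this, because a zero entropy process can be pairwise uncorrelated. Higher correlations need a new idea: since $(n+1)^2-2n^2+(n-1)^2=2$, eigenfunctions with irrational eigenvalues contribute to~\eqref{E:corr} when $k=3$ and $p(n)=n^2$. Hence Proposition~\ref{P:single} below has no direct analogue in that case.

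\subsection{Notation}
We write $[N]:=\{1,\dots,N\}$, $\E_{n\in[N]}:=\frac1N\sum_{n=1}^N$, $\T:=\R/\Z$, and $\e(\xi):=\exp(2\pi i\xi)$. For $\xi\in\T$, $|\xi|$ is the distance from $\xi$ to $0$. A \emph{fraction} is an element $\theta$ of $\Q/\Z$, and $\den\theta$ is its reduced denominator. Unlabelled norms are $L^2(\mu)$ norms or operator norms on $L^2(\mu)$.

We write $Y\ll Y'$ or $Y=O(Y')$ if $|Y|\leq CY'$. The positive constants $c,C$ may change from line to line. They may depend on the polynomials, on fixed exponents, and on the parameter $\lambda$ below, but never on the system, the functions, or $\beta$.

\section{Background and tools}

\subsection{Spectral theory}
A \emph{system} $(X,\mu,S)$ is an invertible measure preserving transformation of a Lebesgue probability space, and $Su:=u\circ S$. The spectral measure of $u\in L^2(\mu)$ is defined by $\int S^nu\cdot\bar u\,d\mu=\int\e(n\xi)\,d\sigma_u(\xi)$. A bounded Borel function $m$ on $\T$ defines the \emph{multiplier} $m(S)$, which satisfies $\norm{m(S)u}^2=\int|m|^2\,d\sigma_u$. We denote by $\Pi(\theta,\rho)$ the multiplier whose symbol is the indicator of $\{\xi\colon|\xi-\theta|\leq\rho\}$.

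The space $L^2(\CK(S))$ is the closed span of the eigenfunctions. The factor $\Krat(S)$ is generated by the $\sigma$-algebras $\CI(S^r)$ of $S^r$-invariant sets, $r\in\N$. We have $\E(u|\CK(S))=0$ if and only if $\sigma_u$ has no atoms, and $\E(u|\Krat(S))=0$ if and only if $\sigma_u$ has no rational atoms.

\subsection{Maximal and variational inequalities}
We use Bourgain's theorem~\cite{B89}: for $p\in\Z[n]$ and $F\in L^2(\mu)$, the averages $\E_{n\in[N]}S^{p(n)}F$ converge almost everywhere, and their maximal function has norm $O(\norm F)$.

If $(\omega(j))_{j\geq0}$ is a non-increasing probability sequence, then $\sum_j\omega(j)S^j$ is a convex combination of ergodic averages. So all such operators are dominated by the ergodic maximal operator, which is bounded on $L^2(\mu)$ by an absolute constant.

For a sequence $(z_N)$ in a Hilbert space and $r>2$, put
$$
V^r(z_N):=\sup_N|z_N|+\sup_{N_1<N_2<\cdots}\Bigl(\sum_i|z_{N_{i+1}}-z_{N_i}|^r\Bigr)^{1/r}.
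$$
The variational ergodic theorem~\cite{B89,JKRW} states that $\norm{V^r(\E_{j\in[L]}S^jF\colon L\in\N)}\ll\norm F$. Throughout, $\lambda>1$ is fixed and $\CD:=\{\lfloor\lambda^i\rfloor\colon i\in\N\}$.

\begin{lemma}\label{L:var}
Let $r>2$. Uniformly in $\theta\in\T$ and $B,\ell\in\N$,
$$
\norm{V^r\bigl(\Pi(\theta,B^{-1}N^{-\ell})F\colon N\in\CD\bigr)}\ll\norm F .
$$
\end{lemma}

\begin{proof}
Apply the variational ergodic theorem to $F(x)\e(z)$ on $X\times\T$, with the rotation by $-\theta$ on $\T$. This gives the bound for the operators $\E_{j\in[L]}\e(-j\theta)S^j$ with $L=BN^\ell$. Their symbols differ from those of the projections by $O(\min(L|\xi-\theta|,(L|\xi-\theta|)^{-1}))$. These differences are square summable over $N\in\CD$, uniformly in $\xi$. Since $V^r$ is at most three times the $\ell^2$ norm, the lemma follows.
\end{proof}

The next two lemmas are standard. We include the short proofs.

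\begin{lemma}[Rademacher--Menshov]\label{L:RM}
Let $(\CU_i)_{i\in[J]}$ and $(\CP_i)_{i\in[J]}$ be two sequences of multipliers. Suppose that the symbols $(m_i)$ of each satisfy $|m_1|+\sum_i|m_{i+1}-m_i|\ll1$ pointwise. Then for every bounded operator $\CG$ on $L^2(\mu)$,
$$
\Norm{\max_{i\in[J]}|\CU_i\CG\CP_iF|}\ll\log^2(2J)\,\norm\CG\,\norm F .
$$
\end{lemma}

\begin{proof}
Put $\CU_0:=0$ and $\CU_I:=\CU_{i'}-\CU_i$ for $I=(i,i']\subset(0,J]$, and define $\CP_I$ likewise. For disjoint intervals, $\sum_I\norm{\CU_IF}^2\ll\norm F^2$, and the same holds for $\CP_I$. Every interval $(0,i]$ is a disjoint union of dyadic intervals of distinct lengths. Hence the maximum is at most
$$
\sum_{k,k'}\Bigl(\sum_{|I|=2^k,\ |I'|=2^{k'}}|\CU_I\CG\CP_{I'}F|^2\Bigr)^{1/2},
$$
where $I,I'$ are dyadic. Each of the $O(\log^2(2J))$ terms has norm $O(\norm\CG\norm F)$.
\end{proof}

\begin{lemma}[Chaining]\label{L:chain}
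Let $2<r<q$, and let $\Gamma$ be a bounded linear map from a Hilbert space to an $L^q$ space. Then
$\norm{\sup_N|\Gamma z_N|}_{L^q}\ll\norm\Gamma\,V^r(z_N)$.
\end{lemma}

\begin{proof}
We may assume that the sequence is finite and that $V^r(z_N)=1$. For $m\geq0$ let $Z_m$ be a maximal $2^{-m}$-separated set of its values. Then $|Z_m|\leq1+2^{mr}$, and $Z_m$ contains all values when $m$ is large. For $z\in Z_{m+1}$ choose $z'\in Z_m$ with $|z-z'|\leq2^{-m}$. We have
$$
\sup_N|\Gamma z_N|\leq\max_{z\in Z_0}|\Gamma z|+\sum_{m\geq0}\ \max_{z\in Z_{m+1}}|\Gamma(z-z')| .
$$
Bounding each maximum by an $\ell^q$ sum shows that the $L^q$ norm is $\ll\norm\Gamma\sum_m2^{mr/q-m}\ll\norm\Gamma$.
\end{proof}

\subsection{Weyl inequalities}
We need the following form of the classical inequality; see~\cite[Proposition~4.3]{GT}.

\begin{lemma}\label{L:Weyl}
Let $\phi$ be a real polynomial of degree at most $d$, and let $\alpha$ be its coefficient of $n^d$. If $|\E_{n\in[N]}\e(\phi(n))|\geq\delta>0$, then there is a positive integer $q\ll\delta^{-C}$ with $|q\alpha\bmod1|\ll\delta^{-C}N^{-d}$. The constants depend only on $d$.
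\end{lemma}

For $M\geq1$ define the \emph{height} of $\xi\in\T$ at scale $M$ by
$$
h_M(\xi):=\min_{\theta\in\Q/\Z}\max(\den\theta,\ M|\xi-\theta|).
$$
The function $h_M$ is even and $M$-Lipschitz, and $1\leq h_M\leq M$. Its sublevel sets are the usual major arcs. Our one deep input is the multilinear Weyl inequality of Kosz, Mirek, Peluse, Wan, and Wright.

\begin{theorem}[{\cite[Section~6]{KMPWW}}]\label{T:KMPWW}
Let $P_1,\dots,P_k\in\Z[n]$ have distinct positive degrees $d_1,\dots,d_k$. Let $1<r_1,\dots,r_k<\infty$ satisfy $1/r:=\sum_i1/r_i<1$. There is $c>0$ with the following property. Let $R\geq1$, $N\in\N$, and $f_1,\dots,f_k\in\ell^1(\Z^k)$. Suppose that, for some $j$, the Fourier transform of $f_j$ in the $j$th variable vanishes on $\{h_{N^{d_j}}\leq R\}$. Then
$$
\Norm{\E_{n\in[N]}\prod_{i=1}^kf_i(\mathbf x-P_i(n)\mathbf e_i)}_{\ell^r(\Z^k)}\ll(R^{-c}+N^{-c})\prod_{i=1}^k\norm{f_i}_{\ell^{r_i}(\Z^k)},
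$$
where $\mathbf e_1,\dots,\mathbf e_k$ is the standard basis.
\end{theorem}

(The versions with averages over $[N]$ and over $(N/2,N]$ are equivalent, by dyadic decomposition.)

\section{An estimate at a single scale}\label{S:single}

In this section and the next, $P,Q\in\Z[n]$ vanish at $0$ and have the same degree $d$ and the same leading coefficient $a>0$. We put $D:=Q-P$ and $\ell:=\deg D$, and assume that $1\leq\ell<d$. We call $\beta\in\T$ \emph{admissible} if $\ell\geq2$ or $\beta=0$. Given a system $(X,\mu,S)$ and a function $v$ with $|v|\leq1$, define
\begin{equation}\label{E:B}
B^\beta_Nu:=\E_{n\in[N]}\,\e(n\beta)\,S^{P(n)}v\cdot S^{Q(n)}u=\E_{n\in[N]}\,S^{P(n)}\bigl(v\cdot\e(n\beta)S^{D(n)}u\bigr).
\end{equation}
This is a contraction of $L^2(\mu)$. We also put
$$
\hh^\beta_N(\xi):=\max(h_{N^\ell}(\xi),\,h_N(\beta)).
$$

\begin{proposition}\label{P:single}
There is $c>0$ such that, for all admissible $\beta$, all $N\in\N$, and all $u\in L^2(\mu)$,
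$$
\norm{B_N^\beta u}^2\ll\int\hh_N^\beta(\xi)^{-c}\,d\sigma_u(\xi).
$$
\end{proposition}

\begin{proof}
Write $B:=B_N^\beta$ and $\hh:=\hh_N^\beta$. It suffices to prove, for $R\geq1$, that
\begin{equation}\label{E:single}
\norm{Bu}\ll R^{-c}\norm u\quad\text{if }\sigma_u(\{\hh\leq2R\})=0 .
\end{equation}
Indeed, the proposition then follows by splitting $u$ according to the dyadic size of $\hh$ and using the Cauchy--Schwarz inequality. Since $\hh\leq N^d$, we may assume that $R\leq N^d$.

Let $M:=4C_0N^d$, where the integer $C_0$ is such that $|P(n)|,|Q(n)|\leq C_0N^d$ for $n\in[N]$. In the first two steps the system is the shift on $Y:=\Z/M\Z$ with the uniform probability measure, and all frequencies of $u$ lie in $\{\hh>R\}$.

\smallskip
\emph{Step 1: an $L^1$ bound on $Y$.}
For a suitable $w$ with $|w|\leq1$ we have $\norm{Bu}_{L^1(Y)}=\E_x\,w(x)Bu(x)$. The substitution $y=x+P(n)$ gives
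$$
\norm{Bu}_{L^1(Y)}\leq\norm\Psi_{L^1(Y)},\qquad \Psi(y):=\E_{n\in[N]}\,\e(n\beta)\,u(y+D(n))\,w(y-P(n)).
$$
Suppose first that $\ell\geq2$. Fix a nonzero Schwartz function $\chi$ on $\R^3$ whose Fourier transform has compact support. For $\mathbf x\in\Z^3$ put $y:=x_1+x_2+x_3$ and
$$
f_1(\mathbf x):=\e(\beta x_1)\chi(\mathbf x/\Lambda),\quad f_2(\mathbf x):=u(y)\chi(\mathbf x/\Lambda),\quad f_3(\mathbf x):=w(y)\chi(\mathbf x/\Lambda).
$$
Either $h_N(\beta)>R$, or $h_{N^\ell}>R$ at all frequencies of $u$. The height is continuous, so for large $\Lambda$ the hypothesis of Theorem~\ref{T:KMPWW} holds with $j=1$ or $j=2$ for the polynomials $-n,\,-D,\,P$. Apply that theorem with exponents $8,2,8$, so that $r=4/3$. Dividing by $\Lambda^{3/r}$ and letting $\Lambda\to\infty$, we get $\norm\Psi_{L^r(Y)}\ll R^{-c}\norm u_{L^2(Y)}$.

If $\ell=1$, then $\beta=0$, and the same argument works on $\Z^2$ with $f_1$ omitted. In both cases
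\begin{equation}\label{E:L1}
\norm{Bu}_{L^1(Y)}\ll R^{-c}\norm u_{L^2(Y)}.
\end{equation}

\emph{Step 2: an $L^2$ bound on $Y$.}
Let $m(\xi):=\E_{n\in[N]}\e(\xi Q(n))$. By Lemma~\ref{L:Weyl}, the set $\{|m|\geq\delta\}$ is covered by $O(\delta^{-C})$ arcs of length $O(\delta^{-C}N^{-d})$. It therefore contains $O(\delta^{-2C})$ points of $M^{-1}\Z/\Z$. Hence $\sum_{\xi\in M^{-1}\Z/\Z}|m(\xi)|^{C'}\ll1$ for some constant $C'>2$.

By the Hausdorff--Young and H\"older inequalities, $m(S)$ is then bounded from $L^2(Y)$ to $L^q(Y)$, where $1/q=1/2-1/C'$. Since $|Bu|\leq m(S)|u|$, we obtain $\norm{Bu}_{L^q(Y)}\ll\norm u_{L^2(Y)}$. As $q>2$, combining this with~\eqref{E:L1} by H\"older's inequality gives
\begin{equation}\label{E:L2}
\norm{Bu}_{L^2(Y)}\ll R^{-c}\norm u_{L^2(Y)}.
\end{equation}

\emph{Step 3: a general system.}
Let $u$ be as in~\eqref{E:single}. For $x\in X$ and $j\in[M]$ put $u_x(j):=u(S^jx)$ and $v_x(j):=v(S^jx)$, and regard these as functions on $Y$. Let $B_x$ be the operator~\eqref{E:B} on $Y$ formed with $v_x$. Then $Bu(S^jx)=B_xu_x(j)$ for $M/4<j\leq3M/4$. Let $u'_x$ be the part of $u_x$ with frequencies in $\{\hh\leq R\}$. By~\eqref{E:L2},
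$$
\norm{Bu}^2\leq2\int\norm{B_xu_x}^2_{L^2(Y)}\,d\mu\ll R^{-2c}\norm u^2+\int\norm{u'_x}_{L^2(Y)}^2\,d\mu .
$$
The last integral equals
$$
\int\sum_{\zeta\in M^{-1}\Z/\Z,\ \hh(\zeta)\leq R}\bigl|\E_{j\in[M]}\e(j(\xi-\zeta))\bigr|^2\,d\sigma_u(\xi).
$$
If $\hh(\zeta)\leq R$ and $\hh(\xi)>2R$, then $|\xi-\zeta|\geq RN^{-\ell}\geq R/M$. So the inner sum is $O(1/R)$ for $\sigma_u$-almost every $\xi$. This proves~\eqref{E:single}.
\end{proof}

\section{Convergence of the bilinear averages}\label{S:bilinear}

We keep the notation of Section~\ref{S:single} and fix an admissible $\beta$. In this section we prove Theorem~\ref{T:bilinear}.

\subsection{The model operators}
For $s\geq0$ let $\CF_s$ be the set of fractions with denominator less than $2^s$. It has at most $4^s$ elements, and they are more than $4^{-s}$ apart. For $s\geq1$ let $\Sigma_s:=\CF_s\setminus\CF_{s-1}$, let $b_s$ be an element of $\CF_s$ closest to $\beta$, and put
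$$
\Theta_s:=\{\theta\in\CF_s\colon\theta\in\Sigma_s\text{ or }b_s\in\Sigma_s\}.
$$
Each $b_s$ is admissible. Let $\ve_0:=1/(200d)$, and let $A\geq200d$ be a constant to be fixed below. For $s,t\geq1$ define
$$
\CD_s:=\{N\in\CD\colon N\geq2^{As},\ N|\beta-b_s|\leq16^{-s}\},\qquad
\CD_{s,t}:=\{N\in\CD_s\colon2^t\leq N^{\ve_0}\}.
$$
For $u\in L^2(\mu)$, $\theta\in\Theta_s$, and a fraction $\eta$, let
$$
u_{s,\theta,N}:=\Pi(\theta,16^{-s}N^{-\ell})u,\qquad
G_s(\eta,\theta):=\lim_{N\to\infty}\E_{n\in[N]}\e(\eta P(n)+\theta D(n)+b_sn).
$$
The coefficient of $n^d$ in this phase is $a\eta$. Letting $N\to\infty$ in Lemma~\ref{L:Weyl} therefore gives
\begin{equation}\label{E:Gauss}
|G_s(\eta,\theta)|\ll(\den\eta)^{-c}.
\end{equation}

For $j\geq0$ let $\omega_N(j)$ be the length of $\{\tau\in[0,1]\colon\lfloor a(N\tau)^d\rfloor=j\}$. This is a non-increasing probability sequence, and $\sum_{j<J}\omega_N(j)\leq J^{1/d}/N$ for $J\in\N$. Its Fourier series $k_N(\zeta):=\sum_j\omega_N(j)\e(j\zeta)$ satisfies
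\begin{equation}\label{E:kN}
|k_N(\zeta)-1|\ll N^d|\zeta|,\qquad |k_N(\zeta)|\ll(N^d|\zeta|)^{-1/d}.
\end{equation}
For the second bound, estimate the first $\lceil1/|\zeta|\rceil$ terms trivially and sum the rest by parts. Let $U_{N,\eta}:=\sum_j\omega_N(j)\e(-j\eta)S^j$, which is the multiplier with symbol $k_N(\xi-\eta)$. The model operators are
$$
B_N^{s,t}u:=\sum_{\eta\in\Sigma_t}\sum_{\theta\in\Theta_s}G_s(\eta,\theta)\,U_{N,\eta}(v\cdot u_{s,\theta,N}),\qquad N\in\CD_{s,t}.
$$

\begin{proposition}\label{P:model}
If $A$ is large enough in terms of $P$ and $Q$, then for every $u\in L^2(\mu)$,
$$
\sum_{N\in\CD}\Norm{B_N^\beta u-\sum_{s,t\colon N\in\CD_{s,t}}B_N^{s,t}u}^2<\infty .
$$
\end{proposition}

\begin{proof}
We make three approximations. In each one the error has finite norm in $\ell^2(\CD;L^2(\mu))$.

\smallskip
\emph{Step 1: restricting the spectrum of $u$.}
Fix $N$. The fractions $b_s$ with $N\in\CD_s$ have denominators at most $N^{1/A}$ and lie within $1/N$ of $\beta$, so they all coincide. Hence the sets $\Theta_s$ with $N\in\CD_s$ are disjoint. Together they contain at most $N^{2/A}$ fractions, and the arcs $\{|\xi-\theta|\leq16^{-s}N^{-\ell}\}$ around these fractions are disjoint. Let $E_N$ be the complement of the union of these arcs. We claim that
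\begin{equation}\label{E:minor}
\sum_{N\in\CD}\one_{E_N}(\xi)\,\hh_N^\beta(\xi)^{-c}\ll1\qquad\text{for all }\xi\in\T,
\end{equation}
where $c$ is as in Proposition~\ref{P:single}.

Fix $\xi$ and put $\gamma_s(N):=\max(N^\ell\dist(\xi,\CF_s),\,N|\beta-b_s|)$. Suppose that $N\geq2^{As}$ and $\gamma_s(N)\leq16^{-s}$. Take $\theta\in\CF_s$ closest to $\xi$, and let $s'\leq s$ be minimal with $\theta,b_s\in\CF_{s'}$. Then $b_{s'}=b_s$, $N\in\CD_{s'}$, and $\theta\in\Theta_{s'}$, so $\xi\notin E_N$.

Now suppose that $\xi\in E_N$. Let $s$ be minimal such that $\CF_s$ contains fractions attaining the minima in $h_{N^\ell}(\xi)$ and $h_N(\beta)$. Then $\hh_N^\beta(\xi)\geq\max(2^{s-1},\gamma_s(N))$. By the previous paragraph, either $N<2^{As}$ or $\gamma_s(N)>16^{-s}$. So the sum in~\eqref{E:minor} is
$$
\ll\sum_{s\geq1}2^{-cs/2}\Bigl(\#\{N\in\CD\colon N<2^{As}\}+\sum_{N\in\CD,\ \gamma_s(N)>16^{-s}}\min(1,\gamma_s(N)^{-c/2})\Bigr).
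$$
Since $\gamma_s(N)/N$ is non-decreasing in $N$, the bracket is $O(s)$. This proves~\eqref{E:minor}. By Proposition~\ref{P:single} we may therefore replace $B_N^\beta u$ by
$$
\sum_{s\colon N\in\CD_s}\ \sum_{\theta\in\Theta_s}B_N^\beta u_{s,\theta,N}.
$$

\emph{Step 2: replacing $\e(n\beta)S^{D(n)}$ by a scalar.}
For $n\in[N]$,
\begin{multline*}
\norm{\e(n\beta)S^{D(n)}u_{s,\theta,N}-\e(\theta D(n)+b_sn)u_{s,\theta,N}}^2\\
\ll\int_{N^\ell|\xi-\theta|\leq16^{-s}}\bigl(N^\ell|\xi-\theta|+N|\beta-b_s|\bigr)^2\,d\sigma_u(\xi).
\end{multline*}
Summing geometric series, we see that the sum of the right-hand side over $N\in\CD_s$ is $O(16^{-2s}\norm u^2)$. Moreover $\sum_s|\Theta_s|\,16^{-s}<\infty$. By~\eqref{E:B} we may thus replace $B_N^\beta u_{s,\theta,N}$ by $m_{s,\theta,N}(S)(v\cdot u_{s,\theta,N})$, where
$$
m_{s,\theta,N}(\xi):=\E_{n\in[N]}\e(\xi P(n)+\theta D(n)+b_sn).
$$

\emph{Step 3: the circle method.}
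Let $N\in\CD_s$, and let $\CF$ be the union of the sets $\Sigma_t$ with $2^t\leq N^{\ve_0}$. We claim that, for some $c_1>0$ independent of $A$,
\begin{equation}\label{E:circle}
m_{s,\theta,N}(\xi)=\sum_{\eta\in\CF}G_s(\eta,\theta)\,k_N(\xi-\eta)+O(N^{-c_1})\qquad\text{for all }\xi\in\T .
\end{equation}
Let $\eta_0\in\CF$ be closest to $\xi$. There are at most $N^{2\ve_0}$ other elements of $\CF$, each at distance at least $N^{-2\ve_0}/2$ from $\xi$. By~\eqref{E:kN} they contribute $O(N^{4\ve_0-1})$ to the sum.

If $|\xi-\eta_0|>N^{\ve_0-d}$, then the term $\eta_0$ is $O(N^{-\ve_0/d})$ by~\eqref{E:kN}, and $m_{s,\theta,N}(\xi)=O(N^{-c})$ by Lemma~\ref{L:Weyl}.

Suppose instead that $\zeta:=\xi-\eta_0$ satisfies $|\zeta|\leq N^{\ve_0-d}$. The sequence $\e(\eta_0P(n)+\theta D(n)+b_sn)$ has a period at most $N^{3\ve_0}$. On an interval of that length in $[0,N]$, the function $\e(\zeta P(n))$ varies by $O(N^{4\ve_0-1})$, and it differs from $\e(\zeta\lfloor an^d\rfloor)$ by $O(N^{\ve_0-1})$. Summing over full periods gives $m_{s,\theta,N}(\xi)=G_s(\eta_0,\theta)k_N(\zeta)+O(N^{4\ve_0-1})$. This proves~\eqref{E:circle}.

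The total error at scale $N$ in this step is $O(N^{2/A-c_1}\norm u)$. It is summable over $\CD$ once $A\geq4/c_1$, and we fix such an $A$.
\end{proof}

\subsection{A maximal inequality}
Fix $s,t\geq1$ and put $R:=2^{s+t}$ and $\rho:=R^{-20d}$. There are at most $R^2$ pairs $(\eta,\theta)\in\Sigma_t\times\Theta_s$, and every $N\in\CD_{s,t}$ satisfies $N\geq R^{100d}$. For a fraction $\theta$ write $\Pi_\theta:=\Pi(\theta,\rho)$. The projections $\Pi_\eta$, $\eta\in\Sigma_t$, are mutually orthogonal, and so are the projections $\Pi_\theta$, $\theta\in\Theta_s$. The decay that we need comes from one operator that does not depend on $N$.

\begin{lemma}\label{L:G}
For every system and every $v$ with $|v|\leq1$, the operator
$$
\CG F:=\sum_{\eta\in\Sigma_t}\sum_{\theta\in\Theta_s}G_s(\eta,\theta)\,\Pi_\eta(v\cdot\Pi_\theta F)
$$
satisfies $\norm\CG\ll R^{-c}$.
\end{lemma}

\begin{proof}
Let $N_0:=R^{10}$. For $n\in[N_0]$, the operators $\Pi_\eta S^{P(n)}$ and $S^{D(n)}\Pi_\theta$ differ from $\e(\eta P(n))\Pi_\eta$ and $\e(\theta D(n))\Pi_\theta$ by $O(N_0^d\rho)$ in norm. The sequence whose mean is $G_s(\eta,\theta)$ has a period at most $R^2$. Hence
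$$
\Norm{\CG-\Bigl(\sum_{\eta\in\Sigma_t}\Pi_\eta\Bigr)B_{N_0}^{b_s}\Bigl(\sum_{\theta\in\Theta_s}\Pi_\theta\Bigr)}\ll R^2\bigl(N_0^d\rho+R^2/N_0\bigr)\ll R^{-6}.
$$
If $\theta\in\Theta_s$ and $|\xi-\theta|\leq\rho$, then $\hh_{N_0}^{b_s}(\xi)\geq2^{s-1}$. Otherwise there would be elements of $\CF_{s-1}$ within $2^{s-1}/N_0+\rho<4^{-s}$ of $\theta$ and of $b_s$. This would force $\theta,b_s\in\CF_{s-1}$, contrary to the definition of $\Theta_s$. So Proposition~\ref{P:single} gives $\norm\CG\ll2^{-cs}$.

On the other hand, \eqref{E:Gauss} and the orthogonality of the $\Pi_\eta$ give $\norm\CG\ll4^s2^{-c't}$ for some $c'>0$. Use the first bound if $s\geq c't/4$ and the second otherwise.
\end{proof}

\begin{proposition}\label{P:max}
For every $u\in L^2(\mu)$,
$$
\Norm{\sup_{N\in\CD_{s,t}}|B_N^{s,t}u|}\ll2^{-c(s+t)}\norm u .
$$
\end{proposition}

\begin{proof}
Let $L:=R!$, which is a multiple of all the denominators involved. We abbreviate $u_{s,\theta,N}$ to $u_{\theta,N}$, and note that $\Pi_\theta u_{\theta,N}=u_{\theta,N}$ for $N\in\CD_{s,t}$.

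\smallskip
\emph{Small scales: $N\leq L^4$.}
Put
$$
\CU_N:=\sum_{\eta\in\Sigma_t}U_{N,\eta}\Pi_\eta,\qquad \CP_N:=\sum_{\theta\in\Theta_s}\Pi(\theta,16^{-s}N^{-\ell}).
$$
By~\eqref{E:kN} we have $\norm{U_{N,\eta}-U_{N,\eta}\Pi_\eta}\ll R^{20}/N$. Therefore
$$
\norm{B_N^{s,t}u-\CU_N\CG\CP_Nu}\ll R^{22}N^{-1}\norm u .
$$
These errors add up to $O(R^{-1}\norm u)$ over $N\in\CD_{s,t}$.

The projections $\CP_N$ decrease with $N$. By~\eqref{E:kN}, the symbols of the $\CU_N$ have total variation $O(1)$ along $\CD$ at every point. The number of scales in this range is $O(\log L)=O(R^2)$. Lemmas~\ref{L:RM} and~\ref{L:G} now bound the supremum over this range by $O(R^{-c}\log^2R\,\norm u)$ in norm.

\smallskip
\emph{Large scales: $N>L^4$.}
Let
$$
\widetilde U_N:=\sum_{m\geq0}\Bigl(\sum_{0\leq j<L}\omega_N(Lm+j)\Bigr)S^{Lm}.
$$
Its coefficients are non-increasing, so it is dominated by the ergodic maximal operator of $S^L$. The sequence $\omega_N$ is non-increasing with $\omega_N(0)\leq1/N$. Thus shifting it by at most $L$, or averaging it over consecutive blocks of length $L$, changes it by $O(L/N)$ in $\ell^1$. Since $\e(L\eta)=1$, it follows that for $0\leq i<L$,
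$$
\Norm{S^iU_{N,\eta}-\e(i\eta)\,\widetilde U_N\,\E_{0\leq j<L}\,\e(-j\eta)S^j}\ll L/N .
$$
Also $\norm{S^ju_{\theta,N}-\e(j\theta)u_{\theta,N}}\ll LN^{-1}\norm u$ for $0\leq j<L$. Define
\begin{align*}
\hat v_x(\zeta)&:=\E_{0\leq j<L}\,v(S^jx)\,\e(-j\zeta),\\
F_{N,i}(x)&:=\sum_{\eta\in\Sigma_t}\sum_{\theta\in\Theta_s}G_s(\eta,\theta)\,\hat v_x(\eta-\theta)\,u_{\theta,N}(x)\,\e(i\eta).
\end{align*}
The two estimates above give
$$
\norm{S^iB_N^{s,t}u-\widetilde U_NF_{N,i}}\ll R^2LN^{-1}\norm u .
$$
These errors add up to $O(R^{-1}\norm u)$ over $N>L^4$. We use that $S^i$ preserves $\mu$, apply the maximal ergodic theorem for $S^L$, and average over $i$. With suprema over the present range of $N$, we get
\begin{equation}\label{E:large}
\Norm{\sup_N|B_N^{s,t}u|}^2\ll\int\E_{0\leq i<L}\sup_N|F_{N,i}(x)|^2\,d\mu(x)+R^{-2}\norm u^2 .
\end{equation}

Fix $x$ and let $\Gamma_x$ map $z\in\ell^2(\Theta_s)$ to the function
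$$
i\mapsto\sum_{\eta,\theta}G_s(\eta,\theta)\,\hat v_x(\eta-\theta)\,z_\theta\,\e(i\eta)
$$
on $\Z/L\Z$, with the uniform probability measure. Consider the operator $\CG$ for the shift on $\Z/L\Z$ and the function $j\mapsto v(S^jx)$, $0\leq j<L$. Its matrix coefficient between the characters of frequencies $\theta$ and $\eta$ is $G_s(\eta,\theta)\hat v_x(\eta-\theta)$. So by Lemma~\ref{L:G}, $\Gamma_x$ has norm $O(R^{-c})$ as a map into $L^2$. As a map into $L^\infty$ it has norm at most $R^2$. By H\"older's inequality there is $q>2$, depending only on $c$, such that $\Gamma_x$ has norm $O(R^{-c/2})$ as a map into $L^q$.

Fix $r\in(2,q)$ and apply Lemma~\ref{L:chain} to $z_N:=(u_{\theta,N}(x))_{\theta\in\Theta_s}$. Together with Minkowski's inequality, this gives
$$
\E_{0\leq i<L}\sup_N|F_{N,i}(x)|^2\ll R^{-c}\,V^r(z_N)^2\ll R^{-c}\sum_{\theta\in\Theta_s}V^r(u_{\theta,N}(x))^2 .
$$
By Lemma~\ref{L:var}, applied to the functions $\Pi_\theta u$, the integral of the last sum is $\ll\sum_\theta\norm{\Pi_\theta u}^2\leq\norm u^2$. Inserting this in~\eqref{E:large} completes the proof.
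\end{proof}

\subsection{Proof of Theorem~\ref{T:bilinear}}
We may assume that $|u|,|v|\leq1$. Composing $u$ and $v$ with powers of $S$, and replacing $S$ by $S^{-1}$ if necessary, we may also assume that $P$ and $Q$ are as in Section~\ref{S:single}. We first show that
\begin{equation}\label{E:zero}
B_N^\beta u\to0\ \text{ a.e., if $\beta$ is admissible and $\sigma_u$ has no rational atoms.}
\end{equation}

Fix $s,t$ such that $\CD_{s,t}$ is infinite, and let $\theta\in\Theta_s$. Since $\sigma_u(\{\theta\})=0$, we have $u_{s,\theta,N}\to0$ in $L^2(\mu)$. By Lemma~\ref{L:var}, the convergence along $\CD$ also holds almost everywhere and is dominated in $L^2(\mu)$. Hence $\sup_{N\geq N_1}|u_{s,\theta,N}|\to0$ in $L^2(\mu)$ as $N_1\to\infty$. The operators $U_{N,\eta}$ are dominated by the ergodic maximal operator, so
$$
\lim_{N_1\to\infty}\Norm{\sup_{N\in\CD_{s,t},\ N\geq N_1}|B_N^{s,t}u|}=0 .
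$$
This is trivially true also when $\CD_{s,t}$ is finite. Proposition~\ref{P:max} allows us to sum it over $s$ and $t$. With Proposition~\ref{P:model} we conclude that $B_N^\beta u\to0$ almost everywhere along $\CD$. Since $u$ and $v$ are bounded, it follows that $\limsup_N|B_N^\beta u|\leq2(\lambda-1)$ almost everywhere. Letting $\lambda\to1$ along a sequence proves~\eqref{E:zero}.

For part~(i), it remains to prove convergence when $u$ is $\Krat(S)$-measurable. If $u$ is bounded and $S^r$-invariant, split $n$ into residue classes modulo $r$ and apply Bourgain's theorem to $v$. Such functions are dense in $L^2(\Krat(S))$, and Bourgain's maximal inequality lets us pass to the limit.

Part~(ii) follows from~\eqref{E:zero} if $\ell\geq2$. If $\ell=1$, write $D(n)=a'n$ and choose $\alpha\in\T$ with $a'\alpha=\beta$. Consider the product of $S$ with the rotation by $\alpha$ on $\T$, and the functions $u(x)\e(z)$ and $v(x)\e(-z)$. The averages~\eqref{E:bilinear} are the untwisted averages of these two functions. The spectral measure of the first is a translate of $\sigma_u$, so it has no atoms, and~\eqref{E:zero} applies. \qed

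\section{Convergence for thin functions}

\subsection{Examples of thin functions}
The next lemma shows that Theorem~\ref{T:main} is a special case of Theorem~\ref{T:thin}.

\begin{lemma}\label{L:thin}
The thin functions form a closed subspace of $L^2(\mu)$ that contains $L^2(\CK(T))$. Under either hypothesis of Theorem~\ref{T:main}, the function $f$ is thin.
\end{lemma}

\begin{proof}
For a sum of two thin functions, add the corresponding subspaces. Closedness follows from $\int|W_Hf-W_Hf'|^2\,d\mu=H\norm{f-f'}^2$. If $f$ is $\CK(T)$-measurable, let $V(x)$ be the span of $W_Hf(x)$.

Suppose that (i) holds, and let $\sigma_x$ be the spectral measure of $f$ in the ergodic component of $x$. Since $\sigma_f=\int\sigma_x\,d\mu(x)$, under either form of the hypothesis almost every $\sigma_x$ is singular. Put $\mathbf w_\xi:=(\e(h\xi))_{h\in[H]}$. The vectors $H^{-1/2}\mathbf w_{j/H}$, $j\in[H]$, form an orthonormal basis of $\C^H$. Let
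$$
\kappa_j(x):=\frac1H\,\E\bigl(|\langle W_Hf,\mathbf w_{j/H}\rangle|^2\,\big|\,\CI(T)\bigr)(x)=\frac1H\int|\langle\mathbf w_\xi,\mathbf w_{j/H}\rangle|^2\,d\sigma_x(\xi),
$$
and let $V(x)$ be spanned by the vectors $\mathbf w_{j/H}$ with $\kappa_j(x)>1$. The left-hand side of~\eqref{E:thin} is then $\int\sum_j\min(1,\kappa_j)\,d\mu$. By bounded convergence it suffices to show that $\frac1H\sum_j\min(1,\kappa_j(x))\to0$ when $\sigma_x$ is singular.

Given $\ve>0$, choose a compact set $E$ with $\sigma_x(\T\setminus E)<\ve$, and a finite union $J\supset E$ of open arcs of total length less than $\ve$. Let $\delta:=\dist(E,\T\setminus J)>0$. We have $|\langle\mathbf w_\xi,\mathbf w_{j/H}\rangle|\leq1/\delta$ for $\xi\in E$ and $j/H\notin J$. Hence
$$
\frac1H\sum_j\min(1,\kappa_j(x))\leq\frac{\#\{j\colon j/H\in J\}}H+\ve+\frac{\sigma_x(\T)}{H\delta^2},
$$
which is less than $3\ve$ for large $H$.

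Suppose that (ii) holds. By the Peter--Weyl theorem it suffices to treat $f(z,y)=\psi(z)\psi'(y)$, where $\psi'$ lies in a finite dimensional $G$-invariant space with basis $\psi_1,\dots,\psi_m$. Then $T^hf(z,y)=\sum_ic_{h,i}(z)\psi_i(y)$ for some measurable functions $c_{h,i}$. So $W_Hf(z,y)$ lies in the span of the $m$ vectors $(c_{h,i}(z))_{h\in[H]}$. These are $\CK(T)$-measurable, and $m$ does not depend on $H$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:thin}}
Splitting $g$ into $\E(g|\CK(S))$ and the remainder, we may treat two cases separately.

\smallskip
\emph{Case 1: $\E(g|\CK(S))=0$.}
We show that the averages tend to $0$ almost everywhere. Assume that $|g|\leq1$, and put $g_x(n):=g(S^{p(n)}x)$. We claim that for $h\neq h'$ and bounded $\CK(T)$-measurable $\psi$,
\begin{equation}\label{E:pair}
\lim_{N\to\infty}\E_{n\in[N]}\,\psi(T^nx)\,g_x(n+h)\,\overline{g_x(n+h')}=0\quad\text{a.e.}
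\end{equation}
If $\psi$ is an eigenfunction, then $\psi(T^nx)=\e(n\beta)\psi(x)$ for some $\beta$. In this case~\eqref{E:pair} is Theorem~\ref{T:bilinear}(ii) with $Q(n)=p(n+h)$ and $P(n)=p(n+h')$, whose difference has degree $\deg p-1\geq1$. The general case follows by approximating $\psi$ in $L^1(\mu)$ and applying the pointwise ergodic theorem to the error.

Let $\ve>0$, and choose $H$ and $V$ as in~\eqref{E:thin}. Let $\pi(x)$ be the orthogonal projection onto $V(x)$. Write $W:=W_Hf$, $\Delta(x):=\dist(W(x),V(x))$, and $\mathbf g_x(n):=(\overline{g_x(n+h)})_{h\in[H]}$. For almost every $x$ we have $f(T^nx)=o(n)$, and hence
$$
\E_{n\in[N]}f(T^nx)g_x(n)=\frac1H\,\E_{n\in[N]}\langle W(T^nx),\mathbf g_x(n)\rangle+o(1).
$$
Moreover,
\begin{equation}\label{E:split}
|\langle W(T^nx),\mathbf g_x(n)\rangle|\leq\sqrt H\,\Delta(T^nx)+|W(T^nx)|\cdot|\pi(T^nx)\mathbf g_x(n)|,
\end{equation}
and
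$$
|\pi(T^nx)\mathbf g_x(n)|^2=\sum_{h,h'\in[H]}\pi_{h,h'}(T^nx)\,g_x(n+h)\,\overline{g_x(n+h')}.
$$
By~\eqref{E:pair} the terms with $h\neq h'$ average to $0$. The diagonal terms add up to at most the trace $\dim V(T^nx)$.

Now average~\eqref{E:split} over $n$, and use the Cauchy--Schwarz inequality and the pointwise ergodic theorem. Writing $\CI:=\CI(T)$, we get almost everywhere
$$
\limsup_{N\to\infty}\bigl|\E_{n\in[N]}f(T^nx)g_x(n)\bigr|\leq\Bigl(\frac{\E(\Delta^2|\CI)}H\Bigr)^{1/2}+\E(|f|^2|\CI)^{1/2}\Bigl(\frac{\E(\dim V|\CI)}H\Bigr)^{1/2}.
$$
By~\eqref{E:thin}, the integral of the right-hand side is at most $(1+\norm f)\sqrt\ve$. Since $\ve$ is arbitrary, the limit is $0$ almost everywhere.

\smallskip
\emph{Case 2: $g$ is $\CK(S)$-measurable.}
Thinness is not needed here. By the pointwise ergodic theorem we may assume that $f$ is bounded; if $\E(f|\Krat(T))=0$, the bounded approximants can be chosen with the same property. By Bourgain's maximal inequality we may then assume that $Sg=\e(\theta)g$ for some $\theta\in\T$. If $\E(g|\Krat(S))=0$, only irrational $\theta$ occur.

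The averages now equal $g(x)\,\E_{n\in[N]}\e(\theta p(n))f(T^nx)$. They converge almost everywhere by Lesigne's theorem~\cite{L}, which gives this for every real polynomial phase, applied in each ergodic component of $T$. By Weyl's equidistribution theorem, $\E_{n\in[N]}\e(\theta p(n)+n\xi)\to0$ unless both $\theta$ and $\xi$ are rational. So by the spectral theorem the limit is $0$ if $\theta$ is irrational or if $\sigma_f$ has no rational atoms. This proves both assertions of the theorem. \qed

\section{Uniformity, recurrence, and non-singular spectrum}

\subsection{Proof of Corollary~\ref{C:WW}}
Let $g_x(n):=g(S^{p(n)}x)$. By Theorem~\ref{T:bilinear}(i), for almost every $x$ and every $h\in\N$ we have $\E_{n\in[N]}g_x(n+h)\overline{g_x(n)}\to0$. Multiplying $g_x(n)$ by $\e(n\theta)$ does not change the absolute values of these correlations. Van der Corput's inequality therefore gives, for every $H\in\N$,
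$$
\limsup_{N\to\infty}\ \sup_{\theta\in\T}\bigl|\E_{n\in[N]}\e(n\theta)g_x(n)\bigr|^2\ll\norm g_{L^\infty(\mu)}^2/H .
$$
Let $H\to\infty$. \qed

\subsection{Proof of Corollary~\ref{C:rec}}
Put $f:=\E(\one_A|\Krat(T))$ and $g:=\E(\one_A|\Krat(S))$. These functions take values in $[0,1]$ and are positive almost everywhere on $A$. By Lemma~\ref{L:thin}, both $f$ and $\one_A-f$ are thin. So by Theorem~\ref{T:thin} the density exists for almost every $x$ and equals
$$
\delta(x):=\lim_{N\to\infty}\E_{n\in[N]}f(T^nx)\,g(S^{p(n)}x).
$$
Keeping only the multiples of $r\in\N$, we get $r\delta\geq fg-\Delta_r$, where
$$
\Delta_r:=\liminf_{N\to\infty}\E_{n\in[N]}\bigl(|T^{rn}f-f|+|S^{p(rn)}g-g|\bigr).
$$
Since $r$ divides $p(rn)$, Fatou's lemma gives
$$
\int\Delta_r\,d\mu\leq2\norm{f-\E(f|\CI(T^r))}+2\norm{g-\E(g|\CI(S^r))}.
$$
The right-hand side tends to $0$ along $r=k!$. Hence $\inf_r\Delta_r=0$ almost everywhere, and $\delta>0$ almost everywhere on $A$. \qed

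\subsection{Proof of Proposition~\ref{P:sharp}}
We adapt the constructions of~\cite[Lemma~4.1]{FLW} and~\cite[Proposition~1.4]{FH}. Write
$$
d\sigma=\Bigl|\sum_{j\in\Z}c_j\e(j\xi)\Bigr|^2d\xi+\kappa^2\,d\sigma',
$$
where $(c_j)\in\ell^2(\Z)$, $\kappa\geq0$, and $\sigma'$ is a singular probability measure. By hypothesis $c_{j_0}\neq0$ for some $j_0$.

Let $X:=\{-1,1\}^\Z\times\T\times\T$, with the product of the uniform Bernoulli measure, $\sigma'$, and Lebesgue measure. Let $\tau$ be the shift on $\{-1,1\}^\Z$, and put
$$
T(\omega,\xi,z):=(\tau\omega,\xi,z+\xi),\qquad f(\omega,\xi,z):=\sum_jc_j\omega_j+\kappa\,\e(z).
$$
The spectral measure of $f$ is $\sigma$.

The polynomial $p$ is injective on some half-line $n\geq n_0$, and it omits infinitely many integers there. So there is a permutation $\pi$ of $\Z$ with $\pi(p(n))=n+j_0$ for $n\geq n_0$. Choose signs $(\ve_m)_{m\in\Z}$ such that $\E_{n\in[N]}\ve_{p(n)}$ does not converge. Define a measure preserving bijection $\psi$ of $\{-1,1\}^\Z$ by $(\psi\omega)_m:=\ve_m\omega_{\pi(m)}$, and put
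$$
S(\omega,\xi,z):=(\psi^{-1}\tau\psi\omega,\xi,z),\qquad g(\omega,\xi,z):=(\psi\omega)_0 .
$$
Then $S^mg=\ve_m\omega_{\pi(m)}$, and so $\int T^nf\cdot S^{p(n)}g\,d\mu=c_{j_0}\ve_{p(n)}$ for $n\geq n_0$. Thus the integrals of the averages~\eqref{E:main} do not converge. Since these averages are bounded in $L^2(\mu)$, they cannot converge almost everywhere. \qed

\end{document}
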